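# The Furstenberg set estimate modulo $p^h$, uniformly in $p$ and $h$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The sharp planar Furstenberg estimate over $\mathbb Z/p^h\mathbb Z$ is known when $p$ is fixed and $h\to\infty$ (Shen), and when $h=1$ (Lewko; Miao–Xie). We prove it for all prime powers, with constants independent of both $p$ and $h$. For large $p$ we prove a more general inequality with an explicit loss. The main new ingredient is a Szemerédi–Trotter theorem for transversal configurations modulo $p^2$.

## 1. Introduction

Let $p$ be prime, $N=p^h$ and $R_h=\mathbb Z/N\mathbb Z$. A *line* is a pair $\ell=(a,b)\in R_h^2$, identified with the function $\ell(x)=ax+b$ and with its graph. A *flag* is a pair $(\ell,x)$ with $x\in R_h$. Its *point* is $z=(x,\ell(x))$ and its *slope* is $a$. We write $\ell_j,a_j,x_j,y_j,z_j$ for reductions modulo $p^j$; for $j\ge h$ reduction changes nothing. Logarithms are natural, and $\lesssim$ hides an absolute constant.

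A nonempty set $S\subset R_h^d$ is a *$(\theta,\Lambda)$-set* if, for $0\le j\le h$, every class modulo $p^j$ contains at most $\Lambda p^{-\theta j}|S|$ of its elements. Given a nonempty set $L$ of lines and sets $X_\ell\subset R_h$ of size $M$, put
$$E=\{(x,\ell(x)):\ell\in L,\ x\in X_\ell\}.$$
For $s\in(0,1]$ and $t\in(0,2]$, put $\gamma=\min\{t,\frac{s+t}2,1\}$.

### Previous results

The real Furstenberg set conjecture was proved by Ren and Wang [RW], building on Orponen and Shmerkin [OS]. Over $R_h$, the sharp estimate is known in two regimes.

The first is fixed $p$. After partial results of Ren and Shen [RS], Shen proved the following.

**Theorem S** ([Sh, Theorem 6.1]). *Fix $p,s,t$ and $\varepsilon>0$. There are $\eta,c>0$ such that, for all $h$, if $L$ is a $(t,N^\eta)$-set and every $X_\ell$ is an $(s,N^\eta)$-set, then*
$$|E|\ge cMN^{\gamma-\varepsilon}.\tag{1}$$

Shen states the dual form, in which our line $(a,b)$ is a cube and our point $(x,y)$ is the tube of slope $-x$ and intercept $y$. Theorem S gives his sharp bound $\dim_H\ge s+\gamma$ for $(s,t)$-Furstenberg sets in $\mathbb Q_p^2$. Its proof loses powers of $p$, which are absorbed by taking $h$ large.

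The second regime is $h=1$. There (1) follows from the next theorem, obtained independently up to constants by Miao and Xie [MX].

**Theorem L** (Lewko [Le, Theorem 1]). *Any $m$ points and $n$ lines in $\mathbb F_p^2$ have at most $3(mn)^{2/3}+m+n+mn/p$ incidences.*

To my knowledge, (1) was open between these regimes, already for $N=p^2$. Chu [Ch] has incidence bounds over $R_h$ with exponent $11/15$ for lines that are distinct modulo $p$, and Fourier-analytic bounds whose constants depend on $p$.

The intermediate range has a real obstruction. Over the ring $\mathbb F_p[T]/(T^2)$, take $L=\mathbb F_p^2$ and $X_\ell=\mathbb F_p$. Then $s=\frac12$, $t=1$ and $|E|=p^2$, whereas (1) would predict about $p^{5/2}$. A proof must therefore distinguish $\mathbb Z/p^2\mathbb Z$ from a ring with the same residue field and the same scales.

### New results

**Theorem A.** *In Theorem S, the constants $\eta$ and $c$ can be chosen to depend only on $s,t,\varepsilon$. Thus (1) holds uniformly over all prime powers $N$.*

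For large $p$ we prove more. Define the Katz–Tao constants
$$K_\theta(L)=\max_{0\le j\le h}\ \max_{\ell}\ \frac{|\{\ell'\in L:\ell'_j=\ell_j\}|}{p^{\theta(h-j)}}.$$

**Theorem B.** *There is an absolute constant $C$ with the following property. Let $N=p^h$, $0<s\le1$ and $0<\varepsilon\le s/2$. Let $L$ be any nonempty set of lines, and let every $X_\ell$ be an $(s,\Lambda)$-set of size $M$. Then*
$$|E|\ \ge\ (10\log p)^{-Ch/s}\,N^{-\varepsilon}\Lambda^{-5/\varepsilon}\,\frac{M|L|}{\sqrt{K_s(L)K_{2-s}(L)}}.$$
*If $\Lambda=1$, the factor $N^{-\varepsilon}$ can be omitted.*

Call a set of flags *transversal* if no two of its flags have the same $(\ell,x_1)$ and no two have the same $(z,a_1)$. In words, the points used on each line are distinct modulo $p$, and so are the slopes used at each point.

**Theorem C.** *A transversal set $G$ of flags modulo $p^2$, with $m$ points and $n$ lines, satisfies*
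$$|G|\lesssim (mn)^{2/3}+m+n.$$

There is no term $mn/p$ and no restriction on $m,n$.

Theorems B and C use Theorem L but nothing from [Sh]. Theorem B is informative only for large $p$, and Theorem A uses Theorem S for the finitely many primes below a threshold depending on $s$ and $\varepsilon$.

The exponent $\gamma$ cannot be improved. For $s\le t\le2-s$, let $x$, $a$, $b$ run over the integers in $[0,N^s)$, $[0,N^{(t-s)/2})$, $[0,N^{(s+t)/2})$ respectively. In the other ranges, take $X_\ell$ independent of $\ell$ and use $|E|\le M\min\{|L|,N\}$.

Theorem A also makes the usual consequences uniform.

**Corollary.** *For every prime power $N$, with $\eta,c>0$ depending only on $s,t,\varepsilon$:*

1. *If $L$ is a $(t,N^\eta)$-set and $X$ is an $(s,N^\eta)$-set, then $|\{ax+b:(a,b)\in L\}|\ge cN^{\gamma-\varepsilon}$ for some $x\in X$.*
2. *If $X\subset R_h^\times$ is an $(s,N^\eta)$-set, then $|X+X|\,|XX|\ge c|X|N^{\min\{3s/2,1\}-\varepsilon}$.*

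For the first part take $X_\ell=X$. For the second, follow Elekes [El]. The lines $y=u(x-v)$ with $u,v\in X$ form a $(2s,N^{2\eta})$-set, and $X_\ell=X+v$ gives $E\subset(X+X)\times XX$.

### Method and credit

Section 2 proves Theorem C. Treating the slope as a polynomial variable, and applying Bézout's theorem to a polynomial and its derivative, are ideas from [Le, MX]. Differentiating a Fermat-quotient polynomial recalls the work of Heath-Brown and Konyagin [HK] on Heilbronn's sum. What detects $\mathbb Z/p^2\mathbb Z$ here is that a certain derivation has nonzero $p$-th power.

Section 4 uses Theorems L and C to sharpen the high–low inequality of Vinh [Vi] and Guth–Solomon–Wang [GSW]. It rescales phase-space rectangles, as in Cohen–Pohoata–Zakharov [CPZ].

Sections 5 and 6 adapt the semi-well-spaced estimate and the scale decomposition of [RW]. The sharpened inequality avoids losing a factor $p$ on each block of scales, so blocks may be as short as one digit.

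## 2. Szemerédi–Trotter modulo $p^2$

**Lemma 2.1.** *Suppose a nonempty set of flags modulo $p$ has $n$ lines, each in at least $q$ flags, and each of its points is in at least $r$ flags. If $q,r\ge4$ and $n\le pr/4$, then $qr^2\lesssim n$.*

*Proof.* Let there be $I$ flags and $m$ points. Each of $m$, $n$, $mn/p$ is at most $I/4$. Theorem L gives $(mr)^2(nq)\le I^3\le 12^3m^2n^2$. ∎

For a line $\ell=(a,b)$ modulo $p^2$, take integer lifts and define elements of $\mathbb F_p[T]$ by
$$U_\ell=aT+b \bmod p,\qquad V_\ell=\frac{(aT+b)^p-aT^p-b}{p}\bmod p .$$
They do not depend on the lifts, and have degrees at most $1$ and $p$. The polynomial $U_\ell$ determines $\ell_1$. Adding $p(a',b')$ to $\ell$ subtracts $a'T^p+b'$ from $V_\ell$. Hence $\ell\mapsto(U_\ell,V_\ell)$ is injective.

Write $\phi(x)=(x^p-x)/p\bmod p$ for $x\in R_2$. Direct calculation gives
$$V_\ell'=a_1(U_\ell^{p-1}-T^{p-1}),\qquad V_\ell(x_1)=\phi(y)-a_1\phi(x)\quad\text{if }y=\ell(x).\tag{2}$$
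Let $F=\mathbb F_p(T)$.

**Lemma 2.2.** *Let $0\ne Q\in F[U,V]$, with $\deg_UQ\le d$ and $\deg_VQ\le d'<p$. Apart from at most $2(d+p)d'$ exceptions, the lines with $Q(U_\ell,V_\ell)=0$ lie in at most $d$ classes modulo $p$.*

*Proof.* Put $S=(U^p-U)/(T^p-T)\in F[U]$, so that $S(U_\ell)=a_1$. Extend $d/dT$ to a derivation $\partial$ of $F[U,V]$ by
$$\partial U=S,\qquad \partial V=S\,(U^{p-1}-T^{p-1}).$$
By (2) and the chain rule, if a polynomial $P$ vanishes at $(U_\ell,V_\ell)$, then so does $\partial P$.

We have $\partial S=-S/(T^p-T)+(U^p-U)/(T^p-T)^2=0$. The $p$-th power $\partial^p$ is again a derivation. It kills $F$ and $U$, and
$$\partial^pV=S\,\partial^{p-1}(U^{p-1}-T^{p-1})=(p-1)!\,(S^p-S)=S-S^p .$$
Therefore $\partial^pP=(S-S^p)P_V$, where $P_V$ is the partial derivative in $V$.

Let $P$ be an irreducible factor of $Q$ of bidegree $(e,e')$ with $e'\ge1$. If $P\mid\partial P$, then $P\mid\partial^pP$. This is impossible, because $e'<p$ makes $(S-S^p)P_V$ nonzero and of smaller $V$-degree. So $P$ and $\partial P$ are coprime.

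The bidegree of $\partial P$ is at most $(e+2p,e')$. By Bézout's theorem on $\mathbb P^1\times\mathbb P^1$, the two polynomials have at most $2(e+p)e'$ common zeros. Summing over these factors gives at most $2(d+p)d'$ lines. The remaining factors lie in $F[U]$ and allow at most $d$ values of $U_\ell$. ∎

**Lemma 2.3.** *Let a nonempty transversal set of flags modulo $p^2$ have $n$ lines, each in exactly $q$ flags, and at most $m$ points. Put $r=nq/m$. If $q,r\ge200$, then $qr^2\lesssim n$.*

*Proof.* Transversality gives $q,r\le p$. Put $k=\lfloor r/100\rfloor$.

Suppose first that at least $n/2$ lines lie in at most $kp$ classes modulo $p$. Keep only their flags. Repeatedly delete lines in fewer than $q/5$ flags and points in fewer than $r/5$ flags. This removes at most $2nq/5$ flags, so some remain. By transversality, their reductions modulo $p$ satisfy the same lower bounds on degrees. They have at most $\min\{n,kp\}$ lines, so Lemma 2.1 gives the result.

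Assume now that this case does not occur. In particular $n>2kp$. Put $B=\lfloor n/(8kp)\rfloor$. If $B\ge k$, then $n\ge8k^2p\gtrsim qr^2$. So assume $B<k<p$.

The polynomials
$$U^iS^eV^j\qquad(0\le i<p,\quad 0\le e<k,\quad 0\le j\le B)$$
are linearly independent and have $U$-degree below $kp$. Their number is $n'=kp(B+1)\in[n/8,n]$. Since $2(kp+p)B\le n/2$, Lemma 2.2 shows that no nontrivial $F$-linear combination of them vanishes at all our lines. So there is a set $L'$ of $n'$ lines such that
$$\Delta(T)=\det\big(U_\ell^i\,a_1^e\,V_\ell^j\big)_{\ell\in L',\,(i,e,j)}\ne0 .$$
The entries lie in $\mathbb F_p[T]$ and have degree below $p(B+1)=n'/k$. Hence $\deg\Delta\le n^2/k$.

Fix a point $z=(x,y)$ and put $u=T-x_1$. For a line through $z$ we have $U_\ell=y_1+a_1u$. By (2), for $d<p$ the coefficient of $u^d$ in $V_\ell$ is a polynomial in $a_1$ of degree at most $d+1$, depending only on $z$ and $d$. So for $d<k$, the coefficient of $u^d$ in the entry $U_\ell^ia_1^eV_\ell^j$ is a polynomial in $a_1$ of degree at most $d+e+j<3k$, and this polynomial is the same for all lines through $z$. Modulo $u^k$, the rows of the lines through $z$ therefore span an $\mathbb F_p$-space of dimension at most $3k$.

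Let $r_z$ be the number of our flags at $z$ whose line is in $L'$. Invertible $\mathbb F_p$-linear operations on these $r_z$ rows make at least $r_z-3k$ of them divisible by $(T-x_1)^k$. By transversality, distinct points with the same $x_1$ use disjoint sets of rows. Adding the orders of vanishing of $\Delta$ at all elements of $\mathbb F_p$, we get
$$\frac{n^2}k\ge k\sum_z(r_z-3k)\ge k(n'q-3km)\ge knq\Big(\frac18-\frac3{100}\Big).$$
Thus $qk^2\lesssim n$. ∎

*Proof of Theorem C.* For an integer $q\ge200$, let $n_q$ count the lines in at least $q$ flags. Keep exactly $q$ flags on each. Either $n_qq/m<200$ or Lemma 2.3 applies, so
$$n_q\lesssim m^2/q^3+m/q .$$
In particular, $O(\sqrt m)$ lines have degree at least $\max\{200,\sqrt m\}$. Two lines with flags at a common point have different slopes modulo $p$, so they meet only once. These $O(\sqrt m)$ lines therefore carry at most $m+\binom{O(\sqrt m)}2\lesssim m$ flags.

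Put $q_0=\max\{200,(m^2/n)^{1/3}\}$. Lines of degree below $q_0$ carry at most $nq_0$ flags. By dyadic summation, lines of degree between $q_0$ and $\sqrt m$ carry $O(m^2/q_0^2)$ flags. Add the three bounds. ∎

## 3. Tools

Given a set $L$ of lines modulo $p^h$ and a point $z=(x,y)$, let
$$m_j(z)=|\{\ell\in L:\ell(x)\equiv y\pmod{p^j}\}|.$$

**Lemma 3.1** (high–low). *For $h\ge1$ we have $\sum_z\big(m_h(z)-m_{h-1}(z)/p\big)^2\le p^h|L|$. In particular, if $m_{h-1}\le pm_h/2$ on a set $Z$ of points, then $\sum_{z\in Z}m_h(z)^2\le4p^h|L|$.*

*Proof.* We have
$$m_h(z)-\frac{m_{h-1}(z)}p=\frac1N\sum_{\xi\in R_h^\times}\sum_{(a,b)\in L}e^{2\pi i\xi(y-ax-b)/N}.$$
The frequencies $(-\xi a,\xi)$ are distinct for distinct $(\xi,a)$. By Parseval, the sum of squares is $\sum_{\xi\in R_h^\times}\sum_a|\sum_{b:(a,b)\in L}e^{-2\pi i\xi b/N}|^2$. Extending the sum to all $\xi\in R_h$ gives $N|L|$. ∎

Let $\nu$ be a probability measure on flags modulo $N$; we always work on its support. A *variable* is a function of the flag. For variables $F,F'$ define
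$$\langle F\mid F'\rangle(g)=\frac1{\nu\big(F=F(g)\mid F'=F'(g)\big)} .$$
These functions obey the chain rule $\langle F,F'\mid F''\rangle=\langle F\mid F',F''\rangle\langle F'\mid F''\rangle$. Conditional entropy is $H(F\mid F')=\mathbb E\log\langle F\mid F'\rangle$.

**Lemma 3.2.** *Let $W(f,f')\ge0$ satisfy $\sum_fW(f,f')\le1$ for every $f'$. Then $W(F,F')\langle F\mid F'\rangle\le K$ outside an event of probability at most $1/K$. In particular, if $F''$ is a function of $F'$, then $\langle F\mid F'\rangle\le K\langle F\mid F''\rangle$ outside such an event.*

*Proof.* The expectation of $W(F,F')\langle F\mid F'\rangle$ is at most $1$, so Markov's inequality applies. For the second claim, let $W$ be the conditional law of $F$ given $F''$. ∎

**Conventions.** Let $\Theta\ge10\log N$. Write $X\lessapprox Y$ if $X\le\Theta^{O(1)}Y$ with an absolute exponent, and define $\gtrapprox$ and $\approx$ likewise. An event is *large* if its probability is $\gtrapprox1$. Several proofs use a threshold $A=\Theta^C$, with $C$ a sufficiently large absolute constant. Inside such a proof, the hidden exponents do not depend on that $C$.

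**Lemma 3.3** (regularization). *Given a large event $G_0$ and $O(1)$ variables, there is a large $G\subset G_0$ such that, for every tuple $F$ of these variables and every $f\in F(G)$,*
$$\nu(F=f)\approx\nu(G\cap\{F=f\})\approx|F(G)|^{-1}.$$

*Proof.* There are $N^3$ flags. Discard those of mass below $\nu(G_0)/(2N^3)$. By dyadic pigeonholing, there are a large $G_1\subset G_0$ and numbers $\mu_F$ with $\mu_F\le\nu(F=F(g))<2\mu_F$ on $G_1$. Then $|F(G_1)|\le1/\mu_F$.

Let $K=O(1)$ be the number of tuples. Repeatedly delete any nonempty fibre of any $F$ whose remaining mass is below $\mu_F\nu(G_1)/(2K)$. At most half the mass of $G_1$ is deleted, and the rest is the required $G$. ∎

After regularizing, write $[F]=|F(G)|$ and $[F\mid F']=[F,F']/[F']$. We use the following consequences freely.

- On $G$ we have $\langle F\mid F'\rangle\approx[F\mid F']$.
- On every nonempty fibre of $F'$ in $G$, the variable $F$ takes $\approx[F\mid F']$ values, with comparable masses.
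- If $F''$ is a function of $F'$, then $[F\mid F']\lessapprox[F\mid F'']$.

## 4. A sharper high–low inequality

**Lemma 4.1.** *Let $\nu$ be a probability measure on flags modulo $p^2$, and let $L$ be the set of lines in its support. Suppose that everywhere on the support*
$$\langle x_1\mid\ell\rangle\ge q,\qquad\langle a_1\mid z\rangle\ge r,\qquad m_1(z)\le P.$$
*Then $qr^2\le\Theta^{O(1)}pP$.*

*Proof.* Regularize the support with respect to $\ell,x,z,\ell_1,x_1,z_1,a_1$. We may replace $q,r$ by $[x_1\mid\ell]$ and $[a_1\mid z]$. Then $q,r\le p$ and $r\le P$.

Let $A=\Theta^C$. If $qr\le Ap$ we are done. So assume $qr>Ap$, which implies $q,r>A$. Put $n=[\ell]$, $m=[z]$ and $I=|G|$. We show that $qr^2\lessapprox n\lessapprox pP$.

*First inequality.* Let $D_1$ and $D_2$ be the largest sizes of fibres of $(\ell,x_1)$ and of $(z,a_1)$ in $G$. Then $D_1\approx I/(nq)$ and $D_2\approx I/(mr)$. Independently select each point with probability $1/(4D_1)$ and each line with probability $1/(4D_2)$.

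Keep a flag of $G$ if all of the following hold:

- its point and its line are selected;
- no other flag of $G$ with the same $(\ell,x_1)$ has its point selected;
- no other flag of $G$ with the same $(z,a_1)$ has its line selected.

The kept flags are transversal, and each flag is kept with probability at least $1/(32D_1D_2)$. Put $m'=m/D_1$, $n'=n/D_2$ and $I'=I/(D_1D_2)$. Theorem C and Jensen's inequality give
$$I'\lesssim(m'n')^{2/3}+m'+n'.$$
Since $I'\approx n'q\approx m'r$ and $q,r>A$, the last two terms can be absorbed. Cubing gives $qr^2\lessapprox n'\le n$.

*Second inequality.* Let $\bar n=[\ell_1]$ be the number of reduced lines. Suppose every reduced point of $G$ lies on fewer than $\bar n/(2p)$ of them. Lemma 3.1 modulo $p$ and Cauchy–Schwarz then give $[z_1][\ell_1\mid z_1]^2\le p\bar n$. Equivalently, $[x_1\mid\ell_1][a_1\mid z_1]\le p$. The left side is $\gtrapprox qr>Ap$, a contradiction.

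So some reduced point lies on at least $\bar n/(2p)$ reduced lines. Each has $\gtrapprox n/\bar n$ lifts in $L$. Hence $P\gtrapprox n/p$. ∎

In the next proposition, Lemma 3.1 alone would give $p^w$ in place of $p^{w-1}J$.

**Proposition 4.2.** *There is an absolute constant $C_0$ such that the following holds. Let $w\ge1$, $\Theta\ge10\log p^w$, $A=\Theta^{C_0}$ and $0<J\le p/A$. Let $\nu$ be a probability measure on flags modulo $p^w$ whose lines lie in $L$. Suppose that on an event $G_0$ of probability at least $1/\Theta$,*
$$\langle x_1\mid\ell\rangle\ge A,\qquad\langle a_1\mid z\rangle\ge A,\qquad m_{w-1}(z)\le J\langle\ell\mid z\rangle .$$
*Then at some flag of $G_0$,*
$$\langle x\mid\ell\rangle\langle\ell\mid z\rangle\le\Theta^{O(1)}p^{w-1}J .$$

*Proof.* **Step 1: choosing a window.** For $1\le u\le w$ put
$$\sigma_u=\langle x_u\mid\ell,x_{u-1}\rangle,\qquad\rho_u=\langle a_{w-u+1}\mid z,a_{w-u}\rangle .$$
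Their products over an integer interval $S=(i,j]$ are
$$\sigma_S=\langle x_j\mid\ell,x_i\rangle,\qquad\rho_S=\langle a_{w-i}\mid z,a_{w-j}\rangle .$$
A line is determined by a point and a slope, so we must bound $\sigma_{(0,w]}\rho_{(0,w]}$.

On $G_0$ we have $\sigma_1,\rho_w\ge A$. Let $u$ be the largest index with $\sigma_u\ge A$. There are two cases.

- **(I)** $\sigma_u,\rho_u\ge A$. Put $W=\{u\}$.
- **(II)** $u<w$ and $\rho_u,\sigma_{u+1}<A$. Put $W=\{u,u+1\}$.

Pass to a large event on which $W$ is constant. Split $(0,w]$ into $W$ and the intervals before and after it, omitting empty ones.

For a flag $(\ell,x)$, let $P_j$ count the lines $\ell'=(a',b')\in L$ with $\ell'(x)\equiv\ell(x)\pmod{p^{w-1}}$ and $a'\equiv a\pmod{p^{w-j}}$. This is a function of $(z,a_{w-j})$, and its sum over $a_{w-j}$ is $m_{w-1}(z)$. By Lemma 3.2 we may pass to a large event on which, for each right endpoint $j$,
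$$P_j\lessapprox\frac{m_{w-1}(z)}{\langle a_{w-j}\mid z\rangle}\le J\rho_{(0,j]}.\tag{3}$$

Regularize with respect to $\ell,z,x_i,a_{w-i}$, where $i$ runs over $u$ and the endpoints of our intervals. Fix a flag $(\ell^0,x^0)$ of the resulting set $G$, with slope $a^0$. From now on $\sigma$ and $\rho$ denote values at this flag.

**Step 2: rescaling.** Let $S=(i,j]$ be one of our intervals, and put $e=j-i$. Let $G_S$ consist of the flags of $G$ of the form
$$x=x^0+p^ix^*,\qquad a=a^0+p^{w-j}a^*,\qquad\ell(x^0)=\ell^0(x^0)+p^{w-e}b^* .$$
Read $x^*$ and $\ell^*=(a^*,b^*)$ modulo $p^e$, and let $z^*$ be the point of $(\ell^*,x^*)$. Then
$$\ell(x)-\ell^0(x)=p^{w-e}\ell^*(x^*).\tag{4}$$
Let $\nu^*$ be the law of $(\ell^*,x^*)$ conditioned on $G_S$, and let $L^*$ be the set of lines in its support.

The set $G_S$ is a union of fibres of $(\ell,x_i)$ in $G$. On each such fibre, $\ell^*$ is constant, and $x^*$ and $x_j$ determine each other.

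It is also a union of fibres of $(z,a_{w-j})$ in $G$. Indeed, two lines through $z$ differ at $x^0$ by $(a'-a)(x^0-x)$, which is here divisible by $p^{w-e}$. On each such fibre, $z^*$ is constant by (4), and $a^*$ and $a_{w-i}$ determine each other.

Applying regularity on each fibre and averaging, we find that everywhere on the support of $\nu^*$,
$$\langle x^*\mid\ell^*\rangle\gtrapprox\sigma_S,\qquad\langle a^*\mid z^*\rangle\gtrapprox\rho_S .\tag{5}$$
So each line of the support is in $\gtrapprox\sigma_S$ flags, and each point is in $\gtrapprox\rho_S$ flags.

On a fibre of $(z,a_{w-i})$ in $G_S$, both $z^*$ and $a^*$ are constant, and hence so is $\ell^*$. Thus every line of $L^*$ has $\gtrapprox\rho_{(0,i]}$ preimages in $L$. If a line of $L^*$ passes through $z^*$ modulo $p^{e-1}$, then by (4) all its preimages are counted by $P_j$. Write $m^*$ for the counting functions of $L^*$. By (3), on the support of $\nu^*$,
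$$m^*_{e-1}(z^*)\lessapprox J\rho_{(0,j]}/\rho_{(0,i]}=J\rho_S .\tag{6}$$

**Step 3: estimating the pieces.** Since $J\le p/A$, (5) and (6) give $m^*_{e-1}\le pm^*_e/2$ at every point of the support. Lemma 3.1 yields $|L^*|\sigma_S\rho_S\lessapprox p^e|L^*|$, so
$$\sigma_S\rho_S\lessapprox p^{|S|}.\tag{7}$$

For $S=W$ we can do better. In case (I), $e=1$ and (6) says $|L^*|\lessapprox J\rho_u$. Lemma 2.1 applies, because $\sigma_u,\rho_u\ge A$ and $J\le p/A$. It gives $\sigma_u\rho_u^2\lessapprox J\rho_u$, that is, $\sigma_W\rho_W\lessapprox J$.

In case (II), $e=2$. The argument for (5), applied to $x_u$ and $a_{w-u}$, gives
$$\langle x_1^*\mid\ell^*\rangle\gtrapprox\sigma_u,\qquad\langle a_1^*\mid z^*\rangle\gtrapprox\rho_{u+1}.$$
Lemma 4.1 and (6) give $\sigma_u\rho_{u+1}^2\lessapprox pJ\rho_u\rho_{u+1}$. Since $\rho_u,\sigma_{u+1}<A$, we obtain $\sigma_W\rho_W\lessapprox A^3pJ$.

In both cases $\sigma_W\rho_W\lessapprox A^3p^{|W|-1}J$. Multiply this by (7) for the at most two other intervals. ∎

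## 5. One block of scales

A set $L$ of lines modulo $p^h$ is *uniform* if, for each $j$, all its nonempty classes modulo $p^j$ have the same size $\lambda_j$. A measure $\nu$ on flags is *$s$-spread on $L$* if $\ell$ is uniformly distributed on $L$ and
$$\langle x_j\mid\ell\rangle\ge p^{sj}\qquad(0\le j\le h).$$

For $0\le c<d\le h$, we *rescale to $[c,d]$* as follows. Condition on a value of $\ell_c$, fix a line $\ell^0$ in that class, and write $\ell=\ell^0+p^c\ell^*$. Read $\ell^*$ modulo $p^{d-c}$ and put $x^*=x_{d-c}$. The law of $(\ell^*,x^*)$ is $s$-spread on a uniform set with class sizes $\lambda_{c+j}/\lambda_d$. The new point $z^*$ is a function of $z$.

**Proposition 5.1.** *Let $N=p^h$ with $h\ge1$, and let $\nu$ be $s$-spread on a uniform set $L$. Suppose that a real number $n\ge N^s$ satisfies*
$$\lambda_j\le\max\{np^{-(2-s)j},\,p^{s(h-j)}\}\qquad(0\le j\le h).\tag{8}$$
*Put $\Phi=\max\{(n/N^s)^{1/2},\,n/N\}$ and $\Gamma=(10\log p)^h$. Then*
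$$H(\ell\mid z)\le\log\Phi+O(s^{-1}\log\Gamma).$$

*Proof.* Put
$$\Theta=10\log N,\qquad A=\Theta^C,\qquad k=\lceil h/\log p\rceil,\qquad\kappa=\lceil h/k\rceil.$$
We have $\Theta\le\Gamma$ and $p^{k-1}\le e^h\le\Gamma$. Also $\kappa\le\min\{h,10\log p\}$, so
$$\Theta^\kappa=(10\log p)^\kappa(h/\kappa)^\kappa\kappa^\kappa\le\Gamma\cdot e^h\cdot\Gamma\le\Gamma^3 .$$

**Step 1: reduction to broad pencils.** Let $r_0=e^{H(\ell\mid z)-2}$. We may assume $r_0>A^\kappa$, since otherwise we are done.

Let $\theta$ be the probability that $\langle\ell\mid z\rangle\ge r_0$. Since $\mathbb E\langle\ell\mid z\rangle\le N^2$, Jensen's inequality gives
$$H(\ell\mid z)\le\log r_0+\theta\log(N^2/\theta)\le\log r_0+2\theta\log N+1.$$
So $\theta\ge1/(2\log N)$, and this event is large.

On this event, one of the factors in
$$\langle\ell\mid z\rangle=\prod_{i=0}^{\kappa-1}\langle\ell_{(i+1)k}\mid z,\ell_{ik}\rangle$$
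is at least $A$. Pigeonhole the first such factor. We obtain $v<h$ and a large event on which
$$\langle\ell_{v+k}\mid z,\ell_v\rangle\ge A,\qquad\langle\ell\mid z,\ell_v\rangle\ge r_0A^{-\kappa}.$$

Choose a value of $\ell_v$ for which this event is conditionally large, and rescale to $[v,h]$. Hypothesis (8) holds for the new set with $n^*=\max\{np^{-(2-s)v},p^{s(h-v)}\}$, and the new value of $\Phi$ is no larger than the old one. By Lemma 3.2, we may replace $z$ by $z^*$ in the last two inequalities, at a cost of $\Theta^{O(1)}$.

Now drop the stars and let $h,N,n,\Phi,\lambda_j$ refer to the rescaled configuration. Keep the original $\Theta,A,k,\kappa,\Gamma$. Given $z$, the variables $\ell_k$ and $a_k$ determine each other. So on a large event,
$$\langle a_k\mid z\rangle\gtrapprox A,\qquad\langle\ell\mid z\rangle\gtrapprox r_0A^{-\kappa}.\tag{9}$$
It suffices to show that $r:=[\ell\mid z]\le\Gamma^{O(1/s)}\Phi$ for some regularized large subset $G$ of this event.

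**Step 2: a stopping scale.** Put $\tau_j=A2^jnp^{-j}$. By (8), $m_0=|L|\le\tau_0$. Let $w$ be the least $j\in[1,h]$ with $m_j(z)>\tau_j$, or $w=\infty$ if there is none. Pigeonhole so that $w$ is constant.

If $w=\infty$, regularize with respect to $\ell,z$. Then $r\le\tau_h\le A2^h\Phi$, and we are done.

Otherwise, regularize with respect to $\ell,x,z,\ell_w,x_w,z_w,a_k$, and put
$$\bar r=[\ell_w\mid z_w],\qquad\bar q=[x_w\mid\ell_w]\gtrapprox[x_w\mid\ell]\gtrapprox p^{sw}.$$
Let $\bar L$ be the reduction of $L$ modulo $p^w$. Its counting functions are $\bar m_j=m_j/\lambda_w$ for $j\le w$, and $|\bar L|\approx[\ell_w]$.

On $G$ we have $m_{w-1}\le\tau_{w-1}=p\tau_w/2<pm_w/2$. By Lemma 3.1, $\sum\bar m_w^2\le4p^w|\bar L|$, where the sum is over the values of $z_w$ on $G$. On the other hand, $\sum\bar m_w\ge[\ell_w,x_w]\approx|\bar L|\bar q$, and each $\bar m_w$ is $\gtrapprox\max\{\bar r,\tau_w/\lambda_w\}$. Hence
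$$\bar q\,\bar r\lessapprox p^w,\qquad\bar q\,\tau_w\lessapprox p^w\lambda_w .\tag{10}$$

The second inequality gives $\lambda_w\gtrapprox Anp^{-(2-s)w}$, so $\lambda_w>np^{-(2-s)w}$. Thus the second term in (8) is the larger one at $j=w$. Since $2-s\ge s$, it remains the larger one afterwards:
$$\lambda_j\le p^{s(h-j)}\qquad(w\le j\le h).\tag{11}$$

**Step 3: the estimate at scale $w$.** We claim that
$$\bar q\,\bar r^2\lambda_w\le\Gamma^{O(1/s)}n.\tag{12}$$
Put $J=\tau_{w-1}/(\lambda_w\bar r)$. Since $m_w\le m_{w-1}\le\tau_{w-1}$ on $G$, we have $J\ge1$. Since $p^{w-1}\tau_{w-1}=A2^{w-1}n$, it suffices to prove
$$\bar q\,\bar r\le\Gamma^{O(1/s)}p^{w-1}J.$$
If $p\le\Gamma^{C/s}J$, this follows from (10).

Otherwise $p^s\ge A$ and $J\le p/A$. Moreover $k=1$, because $p>\Gamma\ge p^{k-1}$. On $G$ we then have
$$\langle x_1\mid\ell_w\rangle\ge p^s\ge A,\qquad\langle a_1\mid z_w\rangle\gtrapprox[a_1\mid z]\gtrapprox A,\qquad\bar m_{w-1}\le J\bar r\lessapprox J\langle\ell_w\mid z_w\rangle .$$
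Let $\Theta'=\Theta^{O(1)}$ dominate $\Theta$, $1/\nu(G)$ and the factors hidden here. Its exponent does not depend on $C$, so we may assume $A\ge(\Theta')^{C_0+1}$. Apply Proposition 4.2 to the law of $(\ell_w,x_w)$ and the image of $G$, with parameters $\Theta'$ and $\Theta'J$. It gives $\bar q\bar r\lessapprox p^{w-1}J$, which proves (12).

**Step 4: returning to scale $h$.** Suppose $\ell'\equiv\ell$ modulo $p^j$ but not modulo $p^{j+1}$, where $j<h$. The solutions of $\ell'(x)=\ell(x)$ form at most one class modulo $p^{h-j}$. By spreadness and (11), the expected number of lines of $L$ through $z$ that are congruent to $\ell$ modulo $p^w$ is at most
$$\sum_{j=w}^h\lambda_jp^{-s(h-j)}\le h+1 .$$
On the large set $G$, this number is $\gtrapprox[\ell\mid z,\ell_w]$. So $[\ell\mid z,\ell_w]\lessapprox1$, and
$$r=[\ell_w\mid z]\,[\ell\mid z,\ell_w]\lessapprox\bar r .\tag{13}$$

Next fix a nonempty fibre of $(\ell,x_w)$ in $G$. It contains $\approx[x\mid\ell]/[x_w\mid\ell]\gtrapprox N^s/\bar q$ flags, all with the same $z_w$. At each of their points, $G$ has $\approx r$ flags. By (9), only $\lessapprox r/A$ of these have the same $a_k$ as $\ell$, so $\gtrapprox r$ of them have a different $a_k$.

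A line with a different $a_k$ meets $\ell$ in at most $p^{k-1}$ points. All these lines are among the $\lessapprox\bar r\lambda_w$ lines that occur in $G$ with the given $z_w$. Double counting gives
$$rN^s/\bar q\lessapprox p^{k-1}\bar r\lambda_w .\tag{14}$$

Combining (12), (13) and (14),
$$r^2N^s\lessapprox p^{k-1}\bar q\,\bar r^2\lambda_w\le\Gamma^{O(1/s)}n .$$
Thus $r\le\Gamma^{O(1/s)}\Phi$. ∎

## 6. Proofs of Theorems A and B

We continue to write $\Gamma=(10\log p)^h$.

**Proposition 6.1.** *If $\nu$ is $s$-spread on a uniform set $L$ modulo $p^h$, then*
$$H(\ell\mid z)\le\tfrac12\log\big(K_s(L)K_{2-s}(L)\big)+O(s^{-1}\log\Gamma).$$

*Proof.* Put
$$\alpha_j=\log_p\lambda_j-s(h-j),\qquad\beta_j=\log_p\lambda_j-(2-s)(h-j).$$
Then $\max\alpha_j=\log_pK_s(L)$, $\max\beta_j=\log_pK_{2-s}(L)$ and $\alpha_h=\beta_h=0$.

Say that $i$ *dominates* $j$ if $\alpha_j\le\alpha_i$ and $\beta_j\le\beta_i$. Choose a minimal set of indices $c_0<\dots<c_e$ such that every index is dominated by one of them. By minimality, none of them dominates another. Since $\beta_j-\alpha_j$ is nondecreasing in $j$, the sequence $\alpha_{c_i}$ decreases and $\beta_{c_i}$ increases. In particular $\alpha_{c_0}=\max\alpha_j$ and $\beta_{c_e}=\max\beta_j$.

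Cut $[0,h]$ at the $c_i$, and omit intervals of length zero. By the chain rule, $H(\ell\mid z)$ is the sum of $H(\ell_d\mid z,\ell_c)$ over the resulting intervals $[c,d]$. Rescale to $[c,d]$. Since $z^*$ is a function of $z$, the term $H(\ell_d\mid z,\ell_c)$ is at most the average of $H(\ell^*\mid z^*)$ over the values of $\ell_c$.

For the rescaled set, (8) reads
$$\lambda_j/\lambda_d\le\max\{np^{-(2-s)(j-c)},\,p^{s(d-j)}\}\qquad(c\le j\le d).$$
This holds at $j$ if $\alpha_j\le\alpha_d$. When $n=\lambda_c/\lambda_d$, it also holds if $\beta_j\le\beta_c$. There are three kinds of interval.

- On $[0,c_0]$, we have $\alpha_j\le\alpha_d$ throughout. Take $n=p^{s(d-c)}$, so that $\Phi=1$.
- On $[c_i,c_{i+1}]$, each $j$ is dominated by a chosen index that is at most $c$ or at least $d$. Hence $\beta_j\le\beta_c$ or $\alpha_j\le\alpha_d$. Take $n=\lambda_c/\lambda_d$. It lies between $p^{s(d-c)}$ and $p^{(2-s)(d-c)}$, so $\log_p\Phi=(\alpha_c-\alpha_d)/2$.
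- On $[c_e,h]$, we have $\beta_j\le\beta_c$ throughout. Take $n=\lambda_c\ge p^{(2-s)(h-c)}$, so that $\log_p\Phi=(\alpha_c+\beta_c)/2$.

Apply Proposition 5.1 to each interval. The values of $\log_p\Phi$ add up to $(\alpha_{c_0}+\beta_{c_e})/2$. Each error is $O(s^{-1}(d-c)\log(10\log p))$, and the lengths $d-c$ add up to $h$. ∎

*Proof of Theorem B.* First let $\Lambda=1$, and assume only that $|X_\ell|\ge M$.

We pass to a uniform $L'\subset L$ with $|L'|\ge|L|/\Gamma$. For $j=h-1,\dots,0$, sort the classes modulo $p^j$ according to the dyadic range $[2^i,2^{i+1})$ of their number of nonempty subclasses modulo $p^{j+1}$. Keep the range containing the most lines, and keep exactly $2^i$ subclasses in each of its classes. Each step loses a factor at most $2(1+2\log_2p)\le10\log p$.

Choose $\ell$ uniformly in $L'$, and then $x$ uniformly in $X_\ell$. This measure is $s$-spread, and
$$\log|E|\ge H(z)=H(\ell,x)-H(\ell\mid z)\ge\log(M|L'|)-H(\ell\mid z).$$
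Since $K_\theta(L')\le K_\theta(L)$, Proposition 6.1 gives
$$|E|\ge\Gamma^{-O(1/s)}\frac{M|L|}{\sqrt{K_s(L)K_{2-s}(L)}}.\tag{15}$$
This is trivially true for $h=0$ as well.

For general $\Lambda$ we use the standard two-ends reduction. Put $s'=s-\varepsilon\ge s/2$ and $D=\Lambda^{1/\varepsilon}$. For each $\ell$, choose $u\in[0,h]$ and a class $B$ modulo $p^u$ maximizing $p^{s'u}|X_\ell\cap B|$. Then
$$M\le p^{s'u}|X_\ell\cap B|\le\Lambda p^{-\varepsilon u}M .$$
So $p^u\le D$ and $|X_\ell\cap B|\ge M/D$. By maximality, $X_\ell\cap B$ rescales to an $(s',1)$-set in $R_{h-u}$.

There are at most $2D^2$ possible triples $(u,B,\ell(B)\bmod p^u)$. Keep the lines with the most popular triple, and let $(x^0,y^0)$ represent the corresponding class of points. Substitute $x=x^0+p^ux^*$ and $y=y^0+p^uy^*$. The line $\ell$ becomes
$$\ell^*=\big(a,\ (\ell(x^0)-y^0)/p^u\big)\bmod p^{h-u}.$$
This map is at most $p^u$-to-one. Keeping one preimage of each image gives a set $L^*$ with $|L^*|\ge|L|/(2D^3)$.

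For $j\le h-u$, the reduction $\ell_j^*$ determines $\ell_j$. Hence $K_\theta(L^*)\le p^{\theta u}K_\theta(L)$, and
$$K_{s'}(L^*)K_{2-s'}(L^*)\le N^\varepsilon K_s(L^*)K_{2-s}(L^*)\le N^\varepsilon D^2K_s(L)K_{2-s}(L).$$
Apply (15) with exponent $s'$ to the rescaled configuration, whose point set injects into $E$. The additional loss is at most $2D^5N^{\varepsilon/2}$. ∎

*Proof of Theorem A.* If $L$ is a $(t,N^\eta)$-set, then $K_\theta(L)\le N^{\eta-\min\{t,\theta\}}|L|$. Also $\min\{t,s\}+\min\{t,2-s\}=2\gamma$. Theorem B, with $\varepsilon'=\min\{\varepsilon/3,s/2\}$ in place of $\varepsilon$, therefore gives
$$|E|\ge(10\log p)^{-Ch/s}\,MN^{\gamma-\varepsilon'-5\eta/\varepsilon'-\eta}.$$

Choose $p_0=p_0(s,\varepsilon)$ so that $(10\log p)^{C/s}\le p^{\varepsilon/3}$ for all $p\ge p_0$. If $\eta\le\varepsilon\varepsilon'/20$, then (1) holds with $c=1$ for all $p\ge p_0$ and all $h$.

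For the finitely many primes $p<p_0$, apply Theorem S. Taking the least of the resulting values of $\eta$ and $c$ completes the proof. ∎
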